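\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ex}{\xi^{\mathrm{ex}}}
\newcommand{\mult}{\mathsf{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tO}{\tilde O}
\newcommand{\ft}{\mathfrak t}
\title{Stability of syzygies and the\\
Hitchin-Kobayashi correspondence\\ for manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
By work of Donaldson, Mabuchi and Seyyedali, an extremal K\"ahler metric
in $c_1(L)$ forces asymptotic relative Chow stability of $(M,L)$.
We prove that it also stabilizes the equations of $M$ and the relations
among them. For each $p$, the $p$-th syzygy point of the embedding by
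$L^m$ is relatively stable for $m\gg1$, and so are the Hilbert points of
all degrees $k\ge2$ at once. The Hilbert-Mumford weights have a lower
bound of the optimal order $1/m$. This bound, for any one of these
points, characterizes the existence of an extremal metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected complex projective manifold of dimension $n\ge1$
with an ample line bundle $L$. For $m\gg1$ the space $V_m:=H^0(M,L^m)$
embeds $M$ in $\mathbb P^*(V_m)$. For $k\ge2$ and $p\ge0$, multiplication
of sections and the Koszul differential give surjections
\begin{align}
&S^kV_m\longrightarrow V_{km}, \tag{$H_k$}\\
&d:V_m\otimes\Lambda^{p+1}V_m\longrightarrow
\operatorname{Im}d\,\subset\, V_{2m}\otimes\Lambda^pV_m. \tag{$S_p$}
\end{align}
Each is a quotient $E\to Q$ of a representation of $\mathrm{GL}(V_m)$, and
so determines up to scale a vector $\hat M\in(\Lambda^{\dim Q}E)^*$. These
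vectors are the {\it $k$-th Hilbert point} and the {\it $p$-th syzygy
point} (cf.\ \cite{DFS}). The first records the equations of degree $k$ of
$M$. The second records the space $\Ker d/\Lambda^{p+2}V_m$ of $p$-th
linear syzygies among the quadrics through $M$. Thus $(S_0)$ and $(H_2)$
are the same point. We write $(H_\infty)$ for the Chow point.

\medskip
Donaldson \cite{D1} proved asymptotic Chow stability for manifolds of
constant scalar curvature with discrete automorphism group. For extremal
metrics, Mabuchi \cite{M1} proved asymptotic Chow stability relative to a
torus, the group being the product of the special linear groups of the
weight spaces. Stability for the larger group $G(T)$ of Section 2 (cf.\
\cite{Sz}, \cite{AH}) is due to Mabuchi \cite{M2} and Seyyedali \cite{Se};
see also \cite{ST}, \cite{H}. These theorems do not reach $(S_p)$, nor
$(H_k)$ for a fixed $k$, since Chow stability implies Hilbert stability
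only beyond a degree depending on the embedding. Those points have been
studied mainly for general or very symmetric curves (cf.\ \cite{MS},
\cite{AFS}, \cite{DFS}).

Fix a maximal algebraic torus $T$ in the group $\Aut(M,L)$ of
automorphisms of the pair. It contains the scalars. To a $T$-invariant
filtration $\chi$ of $V_m$ we attach in Section 2 the Hilbert-Mumford
weight $\mu(\chi)$ of $\hat M$ relative to $T$, and the size $J_T(\chi)$ of
$\chi$ modulo $T$. We are concerned with the inequality
\begin{equation}
\mu(\chi)\;\ge\;\frac{\delta}{m}\,J_T(\chi)\qquad
\text{for all $T$-invariant filtrations $\chi$ of $V_m$.}\tag{1.1}
\end{equation}

\medskip\noindent
{\bf Main Theorem.} {\em The following conditions are equivalent.
\begin{itemize}
\item[(a)] The class $c_1(L)$ contains an extremal K\"ahler metric.
\item[(b)] For each $p\ge0$ there is $\delta>0$ such that $(S_p)$ satisfies
$(1.1)$ for $m\gg1$.
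\item[(c)] There are $\delta>0$ and $m_0$ such that $(H_k)$ satisfies
$(1.1)$ for all $m\ge m_0$ and all $2\le k\le\infty$.
\item[(d)] For a single $p$ or a single $k$, the point $(S_p)$ or $(H_k)$
satisfies $(1.1)$ for some $\delta>0$ and all $m\gg1$.
\end{itemize}}

\medskip
The order $1/m$ cannot be improved (Remark 6.4). In terms of orbits we
obtain the following, where $G(T')$ and the vector $\zeta$ are defined in
Section 2.

\medskip\noindent
{\bf Corollary.} {\em Assume {\rm (a)}, and let $\hat M$ and $m$ be as in
{\rm (b)} or {\rm (c)}. Then $\hat M$ has closed orbit and finite stabilizer
under $G(T)$. For a subtorus $T'\subset T$ containing the scalars, the
orbit $G(T')\cdot\hat M$ is closed if and only if $\zeta$ is tangent to
$T'$. This holds when $T'$ is the complexified connected center of a
maximal compact subgroup of $\Aut^0(M,L)$.}

\medskip
For instance, if $K_M$ is ample and $L=K_M$, or if $c_1(M)=0$, then for
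each $p$ the $p$-th syzygy point is $\mathrm{SL}(V_m)$-stable for $m\gg1$.
For $k=\infty$ the Corollary gives back the stability theorems of
\cite{M1}, \cite{M2} and \cite{Se}. The main work lies in

\medskip\noindent
{\bf Theorem I.} {\em Condition {\rm (a)} implies {\rm (b)}.}

\medskip
From its case $p=0$, an induction on the degree gives

\medskip\noindent
{\bf Theorem II.} {\em Condition {\rm (a)} implies {\rm (c)}.}

\medskip
The implication from (d) to (a) is short. It rests on Trusiani's solution
\cite{Tr} of the uniform Yau-Tian-Donaldson conjecture, which is used
nowhere else.

\medskip
Let us describe the method. In \cite{D1} and \cite{M1} one finds a zero of
a moment map by means of a Hessian estimate (cf.\ \cite{PS}), at the cost
of powers of $m$. Here no zero is sought. As in \cite{D2}, the weight of
$\chi$ is at least the pairing of $\chi$ with the moment map at any $L^2$
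metric, and a fixed point theorem selects a K\"ahler metric, depending on
$\chi$, at which this pairing is large. Two obstacles arise. First, $\chi$
may oscillate on the scale $m^{-1/2}$, where the curvature cannot detect
it. We show that a filtration of small weight is close to a Toeplitz
operator whose symbol varies only on the scale $m^{-2/5}$. Metrics that are
rough on the latter scale still have a Bergman expansion. Second, the
moment map of $(S_p)$ involves the inverse of the Koszul differential. We
control this inverse by an $L^2$ estimate on $M^{p+2}$.

The thresholds for $m$ are not effective, and the one in (b) depends on
$p$. We do not decide whether $p$ may grow linearly with $m$.

\section{Notation and preliminaries}

A {\it filtration} $\chi$ of a finite-dimensional vector space is a family
of subspaces $\mathcal F^t=\operatorname{span}\{e_i\,;\,\lambda_i\ge t\}$,
where $\{e_i\}$ is a basis and the real numbers $\lambda_i$ are the
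{\it weights}. Filtrations pass to subspaces, to quotients, and to tensor
products, where the weights add. Given a Hermitian metric, we may take
$\{e_i\}$ orthonormal. The {\it weight operator} $A$, defined by
$Ae_i=\lambda_ie_i$, depends only on $\chi$ and the metric, and it is
continuous in the metric.

\medskip\noindent
{\bf Lemma 2.1.} {\em Let $E$ be a filtered Hermitian space with weight
operator $A$, and let $\Pi$ be an orthogonal projection of $E$. Let $W$ be
the sum of the weights of $E/\Ker\Pi$. Then $D:=W-\tr(\Pi A)\ge0$. If
$A\le0$, then every operator $X$ with $X=\Pi X(1-\Pi)$ satisfies}
$$
|\tr(AX^*)|^2\;\le\;D\,\tr(|A|X^*X).
$$

\noindent
{\em Proof}: Identify the quotient with $\operatorname{Im}\Pi$, and let
$A'$ be its weight operator. Take orthonormal eigenbases $\{e_i\}$ of $A$
and $\{f_l\}$ of $A'$, with eigenvalues $\lambda_i$ and $\nu_l$. Since $\Pi$
respects the filtrations, $U_{li}:=\langle e_i,f_l\rangle$ vanishes unless
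$\nu_l\ge\lambda_i$. Hence $D=\sum|U_{li}|^2(\nu_l-\lambda_i)\ge0$. The
operator $A'\Pi-\Pi A$ has entries $U_{li}(\nu_l-\lambda_i)$, and its
Hilbert-Schmidt product with $X$ is $-\tr(AX^*)$. If $A\le0$, then
$0\le\nu_l-\lambda_i\le|\lambda_i|$ whenever $U_{li}\ne0$. The
Cauchy-Schwarz inequality now gives the assertion.\qed

\medskip
Put $N_j:=\dim V_j$ and $\ft:=\operatorname{Hom}(\mathbb C^*,T)\otimes\mathbb R$.
For $\xi\in\ft$, let $\xi_j$ be $1/j$ times the induced endomorphism of
$V_j$. The scalars give an element $1\in\ft$ with $1_j=\operatorname{id}$.
All filtrations of $V_j$ will be $T$-invariant, and all metrics invariant
under the maximal compact subgroup $T_c$ of $T$. If $\chi$ has weight
operator $A$, let $\chi+\xi$ be the filtration with weight operator
$A+\xi_j$. We regard $\xi$ itself as a filtration. Put
\begin{gather*}
\langle\xi,\chi\rangle_j:=N_j^{-1}\tr(\xi_jA),\qquad
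\bar\chi:=\langle1,\chi\rangle_j,\qquad \|\chi\|:=N_j^{-1}\tr|A|,\\
J(\chi):=\lambda_{\max}(\chi)-\bar\chi,\quad
J_T(\chi):=\min_{\xi\in\ft}J(\chi+\xi),\quad
\|\chi\|_T:=\min_{\xi\in\ft}\|\chi+\xi\|.
\end{gather*}
None of these depends on the metric. Note that $J_T(\chi)=0$ only if
$\chi\in\ft$.

Let $E\to Q$ be $(H_k)$ or $(S_p)$, and let $e=k$ or $e=p+2$ accordingly.
A filtration $\chi$ of $V_m$ induces one on $Q$. Let $w(\chi)$ be the mean
of its weights, divided by $e$. For $(H_\infty)$, let $w(\chi)$ be the limit
of these numbers as $k\to\infty$. Define $\zeta\in\ft$ and $\mu$ by
\begin{equation}
\langle\zeta,\xi\rangle_m=w(\xi)\quad(\xi\in\ft),\qquad
\mu(\chi):=w(\chi)-\langle\zeta,\chi\rangle_m.\tag{2.2}
\end{equation}
Then $\mu$ is positively homogeneous, and $\mu(\chi+\xi)=\mu(\chi)$.

For a torus $T'\subset T$ containing the scalars, let $G(T')$ be the
connected subgroup of the centralizer of $T'$ in $\mathrm{GL}(V_m)$ whose
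Lie algebra is orthogonal to that of $T'$ under the trace form. It is
reductive, and it is $\mathrm{SL}(V_m)$ if $T'$ consists of the scalars. The
group used in \cite{M1} is its commutator subgroup, and closedness of an
orbit passes to normal reductive subgroups.

\medskip\noindent
{\em Proof of Corollary, assuming Main Theorem}: A nontrivial one-parameter
subgroup of $G(T)$ gives a filtration $\chi$ orthogonal to $\ft$. Hence
$J_T(\chi)>0$ and $w(\chi)=\mu(\chi)>0$. Up to a positive factor, $w(\chi)$
is the Hilbert-Mumford weight of $\hat M$ (see \cite{Mu}, \S2, for
$k=\infty$). So $\hat M$ is $G(T)$-stable.

Let $T''\subset T\cap G(T')$ be the torus orthogonal to $T'$ in $T$. It acts
on $\hat M$ by a character proportional to $\langle\zeta,\cdot\rangle_m$. If
$\zeta$ is not tangent to $T'$, this character is nontrivial and the orbit
is not closed. Otherwise $T''$ fixes $\hat M$. Its connected centralizer in
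$G(T')$ is $T''\cdot G(T)$, whose orbit is closed. By Luna's criterion
\cite{Lu}, the orbit of a reductive group is closed as soon as the orbit of
the centralizer of a reductive subgroup of the stabilizer is closed. So
$G(T')\cdot\hat M$ is closed. Finally, on the Lie algebra of a maximal
compact subgroup containing $T_c$, both the character acting on $\hat M$ and
the trace form are invariant. Hence $\zeta$ is central.\qed

\medskip
Fix a $T_c$-invariant metric $h_0$ on $L$ with K\"ahler curvature form
$\omega_0\in c_1(L)$. Under (a) we take $\omega_0$ extremal, as we may by
\cite{Ca}. Distances refer to $\omega_0$. For a $T_c$-invariant function $u$,
let $\omega_u$ be the curvature form of $h_u:=h_0e^{-u}$. Put
$$
dv_u:=\frac{\omega_u^n}{n!},\qquad v:=\int_Mdv_u,\qquad
s_u:=\frac n2\,\frac{\operatorname{Ric}(\omega_u)\wedge\omega_u^{n-1}}{\omega_u^n},
$$
where $\operatorname{Ric}(\omega_u)\in c_1(M)$, and let $\bar s$ be the mean of
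$s_u$. Let $\theta_{\xi,u}$ be the Hamiltonian of $\xi\in\ft$ determined by the
action on $(L,h_u)$, so that $\theta_{1,u}=1$. Let $\pr_u$ be the projection of
$L^2(dv_u)$ onto the space of these Hamiltonians. By \cite{FM}, there is
$\ex\in\ft$, independent of $u$, with $\pr_us_u=\bar s+\theta_{\ex,u}$. The
metric $\omega_u$ is extremal exactly when $s_u=\pr_us_u$. With
$(\xi,\xi'):=v^{-1}\int\theta_{\xi,0}\theta_{\xi',0}\,dv_0$, the equivariant
Riemann-Roch theorem gives
\begin{gather*}
N_j=vj^n(1+\bar s/j+O(j^{-2})),\qquad
\langle\xi,\xi'\rangle_j=(\xi,\xi')+O(j^{-1}),\\
\langle1,\xi\rangle_j=(1,\xi)+(\ex,\xi)/j+O(j^{-2}).
\end{gather*}
For $\ell\ge j$, define $\zeta_{j,\ell}\in\ft$ by
$\langle\zeta_{j,\ell},\xi\rangle_j=\langle1,\xi\rangle_\ell$ for all $\xi$. Then,
uniformly in $\ell$,
\begin{equation}
\zeta_{j,\ell}=1+(1/\ell-1/j)\,\ex+O(j^{-2}).\tag{2.3}
\end{equation}
For $(H_k)$ we have $\zeta=\zeta_{m,km}$.

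\section{Bergman kernels of rough metrics}

In this section and the next, $\omega_0$ need not be extremal. Fix a constant
$C_0$. We call $u$ {\it admissible at level} $m$ if
\begin{equation}
\omega_u\ge\omega_0/2,\qquad \|u\|_{C^3}+\sup|s_u|\le C_0,\qquad
\|u\|_{C^{4,1/2}}\le C_0m^{1/5}.\tag{3.1}
\end{equation}
We take $C_0$ so large that $u=0$ is admissible. From now on $m\gg1$, and all
estimates are uniform in admissible $u$ and in the filtrations. The positive
constants $C,c$ may depend on $C_0$ and $p$. The symbol $\tO$ allows a factor
$(\log m)^C$, and {\it negligible} means $O(m^{-l})$ for every $l$. Errors in
operator identities are in the operator norm.

Give $V_j$ the $L^2$ metric of $(h_u^j,dv_u)$. Let $K_j$ be the Bergman kernel,
$\rho_j(x):=K_j(x,x)$, and let $\Op_j(f)$ be the Toeplitz operator of a function
$f$. Differentiate $|F|^2$, for $F\in V_j$, along the real vector field of $\xi$
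and integrate by parts. The divergence of that field involves only three
derivatives of $u$, so we obtain Tuynman's formula in the form
\begin{equation}
\xi_j=\Op_j(\theta_{\xi,u})+O(|\xi|/j).\tag{3.2}
\end{equation}

Put $R_m:=m^{-1/2}(\log m)^3$. The next lemma uses Tian's peak sections
\cite{Ti} and a standard weighted estimate (cf.\ \cite{Li}). We give the proof
because (3.1) does not bound the curvature.

\medskip\noindent
{\bf Lemma 3.3.} {\em Let $m\le j\le4m$. Each $x\in M$ is the center of a
holomorphic chart $\{|z|\le R_m\}$ with a holomorphic frame $\tau$ of $L$, both
independent of $j$, such that $|\tau|^{2j}$ and $dv_u$ equal $e^{-j\pi|z|^2}$ and
the Lebesgue measure $dz$ up to factors $1+\tO(m^{-4/5})$. Moreover, with kernels
written in this frame and errors measured by $h_u^j$:
\begin{itemize}
\item[(i)] $|K_j(y,y')|\le Cm^ne^{-c\sqrt m\,d(y,y')}$ on $M\times M$;
\item[(ii)] $K_j(z,0)=j^n(1+s_u(x)/j)+\tO(m^{n-21/20})$ for $|z|\le R_m$;
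\item[(iii)] $K_j(z,z')=j^ne^{j\pi z\cdot\bar z'}+\tO(m^{n-4/5})$ for
$|z|,|z'|\le R_m/2$.
\end{itemize}}

\noindent
{\em Proof}: Write $|\tau|^2=e^{-\varphi}$. Changes of frame and of coordinates
with bounded coefficients reduce the $3$-jet of $\varphi$ to $\pi|z|^2$. The
quartic terms are then $O(m^{1/5})$. Remove those of type $(4,0)$ by a change of
frame, and those of type $(3,1)$ by a cubic change of coordinates. These changes
create errors $O(m^{2/5}|z|^6)$, which are $O(m^{1/5}|z|^{9/2})$ on the chart. So
$$
\varphi=\pi|z|^2+\varphi_{22}+\varphi',\qquad
|\nabla^i\varphi'|\le Cm^{1/5}|z|^{9/2-i}\quad(i\le2),
$$
where $\varphi_{22}$ has type $(2,2)$ and coefficients $O(m^{1/5})$. With
$\Delta:=\sum\partial_i\bar\partial_i$, we have
$2s_u(x)=-\pi^{-2}\Delta^2\varphi_{22}$ and
\begin{gather*}
e^{-j\varphi}dv_u=e^{-j\pi|z|^2}\bigl(1+q+\tO(m^{-21/20})\bigr)\,dz,\\
q:=-j\varphi_{22}+\pi^{-1}\Delta\varphi_{22}=\tO(m^{-4/5}).
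\end{gather*}
Since $\operatorname{Ric}(\omega_u)=O(m^{1/5})$, H\"ormander's estimate \cite{De}
holds on $L^j$ with constant $C/m$. We also have the mean value inequality
$|F(y)|^2\le Cm^n\int_{d(y,\cdot)\le m^{-1/2}}|F|^2$ for local holomorphic sections.

(i) Let $G:=\vartheta\,e^{j\varphi}(dz/dv_u)\,\tau^j$, where $\vartheta$ is a radial
bump function of radius $m^{-1/2}$ and integral $1$. The projection of $G$ to
$V_j$ is $K_j(\cdot,x)$, and $\|G\|+m^{-1/2}\|\bar\partial G\|\le Cm^{n/2}$. Put
$G':=G-K_j(\cdot,x)$. Embed $M$ in a Euclidean space, and let
$\psi(y):=c(1+m|y-x|^2)^{1/2}$ with $c$ small. Then $e^\psi G'$ is orthogonal to
$V_j$ for the metric $h_u^je^{-\psi}$, so that
$$
\int|G'|^2e^\psi\le\frac Cm\int|\bar\partial G+G'\bar\partial\psi|^2e^\psi.
$$
The term with $\bar\partial\psi$ is absorbed by the left-hand side. Hence
$\int|K_j(\cdot,x)|^2e^\psi\le Cm^n$, and the mean value inequality gives (i).

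(ii) The function $q$ is invariant under $z\mapsto e^{it}z$. Its mean for the
Gaussian density $j^ne^{-j\pi|z|^2}$ is $\Delta^2\varphi_{22}/(2\pi^2j)=-s_u(x)/j$.
Let $G$ be $j^n(1+s_u(x)/j)\tau^j$, cut off radially near $|z|=R_m$. It follows that
$\langle F,G\rangle=(F/\tau^j)(x)+\tO(m^{n/2-21/20})\|F\|$ for $F\in V_j$. As
$\bar\partial G$ is negligible, $G$ is negligibly close to $V_j$. Therefore
$\|G-K_j(\cdot,x)\|=\tO(m^{n/2-21/20})$. The mean value inequality gives (ii) away
from the cutoff, and near the cutoff both sides are negligible.

(iii) Argue in the same way with $j^ne^{j\pi z\cdot\bar z'}\tau^j$, cut off radially
about $z'$, and count $q$ as part of the error.\qed

\medskip
A {\it marginal} of an operator on a tensor product is its partial trace over all
factors but one. The leading term of (3.5) below was found by Finski \cite{Fi} for
a fixed smooth metric.

\medskip\noindent
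{\bf Proposition 3.4.} {\em Let $m\le a,b\le2m$ and $j:=a+b$. The multiplication map
$\mult:V_a\otimes V_b\to V_j$ is surjective, and
\begin{equation}
\mult\mult^*=(ab/j)^n\bigl\{\Op_j\bigl(1+(\tfrac1a+\tfrac1b-\tfrac1j)s_u\bigr)
+o(1/m)\bigr\}.\tag{3.5}
\end{equation}
For $\eta\in\ft$ with $\eta=1+O(1/m)$, the marginal on $V_a$ of
$P^\eta:=\mult^*\eta_j(\mult\mult^*)^{-1}\mult$ is}
\begin{equation}
(N_j/N_a)\bigl\{\Op_a\bigl(\theta_{\eta,u}-(\tfrac1a-\tfrac1j)(s_u-\bar s)\bigr)
+o(1/m)\bigr\}.\tag{3.6}
\end{equation}

\noindent
{\em Proof}: Put $\beta:=1/a+1/b-1/j$. The kernel of $\mult\mult^*$ is $K_aK_b$. By
Lemma 3.3, it differs from $(ab/j)^nK_j(y,x)(1+\beta s_u(x))$ by $\tO(m^{2n-21/20})$
on the chart at $x$, and negligibly elsewhere. Schur's test gives (3.5), and hence
the surjectivity. Together with (3.2) we get
$$
\eta_j(\mult\mult^*)^{-1}=(j/ab)^n\{\Op_j(\theta_{\eta,u}-\beta s_u)+o(1/m)\}.
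$$
The map sending $X$ to the marginal of $\mult^*X\mult$ on $V_a$ is positive, and it
sends $\Op_j(f)$ exactly to $\Op_a(f\rho_b)$. Inserting
$\rho_b=b^n(1+s_u/b+o(1/m))$ and the expansions of $N_a$ and $N_j$, we obtain
(3.6).\qed

\medskip\noindent
{\em Remark $3.7$}. Consider a product of a fixed number of kernels $K_m$ and
$K_{2m}$ whose variables form a connected graph, integrated over some but not all of
the variables. Normalize it by a factor $m^{-n}$ for each kernel and $m^n$ for each
integration. Its {\it flat model} is the same integral over $\mathbb C^n$, formed with
the kernels $j^ne^{j\pi z\cdot\bar z'}$. By Lemma 3.3(i), and likewise in the flat
model, a kernel is negligible beyond the distance $m^{-1/2}(\log m)^2$. So the
integral is negligible unless all free variables are within $R_m/4$ in the chart at
one of them. In that case we may integrate over $|z|\le R_m/2$ only. By Lemma
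3.3(iii), the integral then differs from its flat model by $\tO(m^{-4/5})$.

\medskip
Now let $V:=V_m$, $N:=N_m$, $\Op:=\Op_m$ and $a=b=m$. Let $P:=P^1$, which is the
orthogonal projection of $V\otimes V$ onto $(\Ker\mult)^\perp$. Put
$\hat P:=(m/2)^{-n}\mult^*\mult$. By (3.5), $\hat P=P(1+O(1/m))P$. Number the
factors $0,1$, and write $X_\alpha$ for an operator $X$ on $V$ acting on the factor
$\alpha$. Put
\begin{gather*}
|X|_1:=N^{-1}\tr|X|,\qquad \sigma(X)(x):=m^{-n}X(x,x),\\
\mathcal S(X):=2^{-n}\tr_1(\hat PX_1)=\Op(\sigma(X)),\qquad
\mathcal T(X):=2^{-n}\tr_1(\hat PX_0\hat P),
\end{gather*}
where $X(x,y)$ is the kernel of $X$ and $\tr_1$ is the trace over the factor $1$. We
have $\|\sigma(X)\|_{L^1}\le C|X|_1$ and $|\Op(f)|_1\le C\|f\|_{L^1}$. The operator
$\mathcal T(X)$ is the compression to $V$ of the kernel
$2^nm^{-2n}|K_m(x,y)|^2X(x,y)$.

\medskip\noindent
{\bf Lemma 3.8.} {\em For the norm $|\cdot|_1$, the map $\mathcal T$ has norm at most
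$1+C/m$, and $\mathcal T^2-\mathcal S$ has norm at most $Cm^{-1/2}$.}

\medskip\noindent
{\em Proof}: Both maps are symmetric for the trace pairing, so we may use the
operator norm instead. The first claim holds because $\mathcal T$ is positive and
$\mathcal T(1)=1+O(1/m)$.

In the flat model, rescaled to $m=1$, put
$f_y(z):=e^{2\pi\sqrt{-1}\operatorname{Re}(z\cdot\bar y)}$. Then
$\Op(f_y)=e^{-\pi|y|^2/2}W_y$, where the $W_y$ are the unitary Weyl translations. The
kernels $e^{-\pi|z-z'|^2}$ and $\delta(z-z')$ are the integrals of
$f_y(z)\overline{f_y(z')}$ against $e^{-\pi|y|^2}dy$ and $dy$, respectively. Hence in
this model
$$
\mathcal T(X)=\int W_yXW_y^*\;2^ne^{-2\pi|y|^2}dy,\qquad
\mathcal S(X)=\int W_yXW_y^*\;e^{-\pi|y|^2}dy.
$$
The second density is the convolution square of the first, so
$\mathcal T^2=\mathcal S$ there.

On $M$, let $X^{y,y'}$ be the operator with kernel $K_m(\cdot,y)K_m(y',\cdot)$. By
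Remark 3.7, the kernel of $(\mathcal T^2-\mathcal S)X^{y,y'}$ is $\tO(m^{2n-4/5})$,
and is negligible unless all four points are within $CR_m$ of each other. Any $X$
equals $\iint X(y,y')X^{y,y'}$, with $|X(y,y')|\le Cm^n\|X\|$. Schur's test completes
the proof.\qed

\section{The moment map of a syzygy point}

Fix $p\ge0$ and put $r:=p+1$. Number the factors of $V^{\otimes(r+1)}$ by
$0,\dots,r$. Let $\Alt$ be the antisymmetrizer of the factors $1,\dots,r$, so that
$E=\operatorname{Im}\Alt$. Let $P_\alpha$ be $P$ acting on the factors $0,\alpha$.
Put $\Sigma:=P_1+\dots+P_r$, and let $\Pi$ be the orthogonal projection onto
$\operatorname{Im}\Sigma$. The kernel of $\Sigma$ consists of the sections over
$M^{r+1}$ that vanish on all the diagonals $\{x_\alpha=x_0\}$. Hence
$\Ker d=E\cap\Ker\Sigma$. This description of syzygies goes back to Green \cite{G};
see also \cite{I}.

For a Hermitian operator $A$ on $V$, put $\bA:=A_0+\dots+A_r$. It commutes with
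$\Alt$, as do $\Sigma$ and $\Pi$. Computing in an eigenbasis of $A$, we find for every
operator $Z$ on the factors $0,1$ that
\begin{equation}
\begin{split}
r\tr(\Alt\bA Z)={}&\tbinom{N-1}{p}\tr\bigl((A_0+A_1)Z\bigr)\\
&+\tbinom{N-2}{p-1}\tr\bigl((\tr A-A_1)Z\bigr),
\end{split}\tag{4.1}
\end{equation}
where the traces on the right are over $V\otimes V$.

\medskip\noindent
{\bf Lemma 4.2.} {\em We have $\Pi\le C\Sigma$.}

\medskip\noindent
{\em Proof}: For $x\in M$, let $\varpi(x)$ be the orthogonal projection of $V$ onto
the hyperplane $\mathcal M_x$ of sections vanishing at $x$. By Cauchy's estimates,
\begin{equation}
|G(y)|\le Cm^{(n+1)/2}d(x,y)\|G\|\qquad
(G\in\mathcal M_x,\ d(x,y)\le m^{-1/2}).\tag{4.3}
\end{equation}
The $\mathcal M_x$ form a holomorphic subbundle, so
$\bar\partial\varpi=\varpi(\bar\partial\varpi)(1-\varpi)$. Its second fundamental form
sends $G$ to $dG(x)/\sqrt{\rho_m(x)}$. Thus $|\bar\partial\varpi|\le C\sqrt m$.

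Regard $F\in V^{\otimes(r+1)}$ as a section of $V^{\otimes r}\otimes L^m$ in the
variable $x_0$, and put $F':=\varpi_1\cdots\varpi_rF$. Since
$\|(1-\varpi(x))G\|^2=|G(x)|^2/\rho_m(x)$ for $G\in V$, we have
$\|(1-\varpi_\alpha)F\|^2\le C\langle P_\alpha F,F\rangle$. Therefore
$$
\|F-F'\|^2+m^{-1}\|\bar\partial F'\|^2\le C\langle\Sigma F,F\rangle.
$$
For each $x_0$, both $F'$ and $\bar\partial F'$ take values in
$\mathcal M_{x_0}^{\otimes r}$.

Let $d_0$ be the chordal distance of a fixed projective embedding of $M$. For a large
constant $\kappa$, put
$$
\psi:=n\log\frac{d_0^2}{d_0^2+\kappa/m}\le0,\qquad
\Psi:=\sum_{\alpha=1}^r\psi(x_0,x_\alpha).
$$
The Levi form of $\psi$ is at least $-C(1+m/\kappa)$ times the product metric, with
$C$ independent of $\kappa$. So we can fix $\kappa$ such that the H\"ormander-Demailly
estimate \cite{De} holds on $M^{r+1}$ for the weight $e^{-\Psi}$, with constant $C/m$.
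By (4.3), $\int|G|^2e^{-\psi(x,\cdot)}\le C\|G\|^2$ for $G\in\mathcal M_x$. This
inequality of Hermitian forms passes to tensor powers, so that
$\int|\bar\partial F'|^2e^{-\Psi}\le C\|\bar\partial F'\|^2$. We thus find $F''$ with
$\bar\partial F''=\bar\partial F'$ and
$\int|F''|^2e^{-\Psi}\le C\langle\Sigma F,F\rangle$. The section $F''$ is smooth, and
$e^{-\Psi}$ is not integrable near any point of the diagonals. Hence $F''$ vanishes on
them, and $F'-F''\in\Ker\Sigma$. Consequently
$\|\Pi F\|^2\le\|F-F'+F''\|^2\le C\langle\Sigma F,F\rangle$.\qed

\medskip\noindent
{\bf Lemma 4.4.} {\em Let $W$ be a fixed word in $P_1,\dots,P_r$ containing at least
two different letters, and let $\varsigma$ permute the factors $1,\dots,r$. Then each
marginal of $\varsigma W$ has the form $N^{r-2}(c'\operatorname{id}+o(1))$ for a
constant $c'$.}

\medskip\noindent
{\em Proof}: In $P=\mult^*(\mult\mult^*)^{-1}\mult$, replace the inverse by the first
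$2n+1$ terms of its Neumann series about $(m/2)^n$. By (3.5), this changes the
marginals by $O(N^rm^{-2n-1})=o(N^{r-2})$. A marginal is then a linear combination of
integrals of products of Bergman kernels. Each cycle of $\varsigma$ that avoids the
letters of $W$ splits off. There are at most $r-2$ such cycles, and the rest of the
graph is connected.

Suppose that the open factor belongs to the connected part. Each cycle that splits off
contributes $N$. The connected part is a kernel holomorphic in the first variable and
antiholomorphic in the second. Its flat model is invariant under the Weyl translations.
So it has a constant value on the diagonal, and by polarization it is a constant
multiple of the flat Bergman kernel. By scaling, the constant does not depend on $m$.
Remark 3.7 and Schur's test show that the connected part is a constant plus $o(1)$.

If the open factor lies on a cycle that splits off, that cycle contributes the
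identity. The connected part then contributes its trace, which is $N$ times a constant
plus $o(N)$ by the previous case.\qed

\medskip\noindent
{\bf Proposition 4.5.} {\em We have $\dim Q=\binom NpN_{2m}(1+O(1/N))$. For every
Hermitian operator $A$ on $V$,}
\begin{equation}
\frac{\tr(\Alt\Pi\bA)}{(p+2)\dim Q}=\frac{\tr A}N
-\frac{\tr(\Op(s_u-\bar s)A)}{(p+2)mN}+o(1/m)|A|_1.\tag{4.6}
\end{equation}

\noindent
{\em Proof}: Put $\Omega:=\Sigma^2-\Sigma=\sum_{\alpha\ne\beta}P_\alpha P_\beta$. With
the inverse taken on $\operatorname{Im}\Sigma$, we have the identity
$$
\Pi-\Sigma=-\Omega+\Omega\,\Sigma^{-2}\,\Omega.
$$
By Lemma 4.2, the nonzero spectrum of $\Sigma$ lies in $[c,r]$. Given $\varepsilon>0$,
choose a polynomial $f$ with $|f(t)-t^{-2}|\le\varepsilon$ on this interval. Lemma 4.4
applies to the words in $\Alt(-\Omega+\Omega f(\Sigma)\Omega)$. The remainder of
$\Alt(\Pi-\Sigma)$ lies between $\pm\varepsilon\Omega^2$, and the marginals of $\Omega^2$
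are $O(N^{r-2})$, again by Lemma 4.4. As $\varepsilon$ is arbitrary, each marginal of
$\Alt(\Pi-\Sigma)$ is a scalar of size $O(N^{r-2})$ plus $o(N^{r-2})$. Since
$\tr(\Alt\Sigma)=\binom{N-1}pN_{2m}$, the formula for $\dim Q=\tr(\Alt\Pi)$ follows.

Formula (4.6) holds for $A=1$, because $\tr\Op(s_u-\bar s)=O(N/m)$. So we may assume
$\tr A=0$. Then $\tr(\Alt(\Pi-\Sigma)\bA)=o(N^{r-1})|A|_1$, which is
$o(1/m)|A|_1\dim Q$. It remains to compute $\tr(\Alt\Sigma\bA)=r\tr(\Alt\bA P_1)$. By
(3.6), both marginals of $P$ equal
$$
(N_{2m}/N)\{1-\Op(s_u-\bar s)/(2m)+o(1/m)\}.
$$
Inserting this in (4.1) gives (4.6).\qed

\medskip
Take $u=0$ and $A=\xi_m$ in (4.6). The left-hand side is then $w(\xi)$. By (3.2) and
Lemma 3.3, $\sigma(\xi_m)\to\theta_{\xi,0}$. Hence the vector $\zeta$ of $(S_p)$ satisfies
\begin{equation}
\zeta=1-\frac{\ex}{(p+2)m}+o(1/m).\tag{4.7}
\end{equation}
Now let $A$ be the weight operator of a filtration $\chi$ for an admissible $u$. Let
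$D_u\ge0$ be the number $D$ of Lemma 2.1 for the space $E$, the operator $\bA$ and the
projection $\Alt\Pi$. Combining (3.2), (4.6) and (4.7), we obtain
\begin{equation}
\begin{split}
(p+2)\,\mu(\chi)={}&\frac{D_u}{\dim Q}
-\frac1{vm}\int_M(s_u-\pr_us_u)\,\sigma(A)\,dv_u\\
&+o(1/m)\|\chi\|.
\end{split}\tag{4.8}
\end{equation}

\section{Proof of Theorem I}

Let $\omega_0$ be extremal, and let $\mu$ be the weight of $(S_p)$. If $J_T(\chi)=0$,
there is nothing to prove. After adding an element of $\ft$ and rescaling, we may
therefore assume
\begin{equation}
\lambda_{\max}(\chi)=0,\qquad \|\chi\|=J_T(\chi)=1.\tag{5.1}
\end{equation}
We may also assume $\mu(\chi)\le1/m$. Our aim is to show $\mu(\chi)\ge c/m$. In Steps 2
to 4, $u$ is any admissible function and $A\le0$ is the corresponding weight operator.

\medskip\noindent
{\em Step $1$}. We show that $\|\chi\|_T\ge c$. Let $\chi'$ be any filtration of $V$.
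Lowering its positive weights to $0$ can only lower the weights of $Q$. By Lemma 2.1
and (4.6), applied to the lowered filtration, the negative weights of $Q$ for $\chi'$
have sum at least $-C\|\chi'\|\dim Q$.

Let $F\ne0$ be a vector of top weight, and let $V'\subset V$ be the step of $\chi'$ at
$t=-2\|\chi'\|$. Then $\dim V'\ge N/2$. The map $d$ is injective on $F\otimes\Lambda^rV'$,
since both $\Lambda^rV\to V\otimes\Lambda^{r-1}V$ and multiplication by $F$ are
injective. So at least $c\dim Q$ weights of $Q$ are at least
$\lambda_{\max}(\chi')-2r\|\chi'\|$. It follows that
$$
\mu(\chi')\ge c\,J(\chi')-C\|\chi'\|.
$$
Take $\chi'=\chi+\xi$ with $\|\chi'\|=\|\chi\|_T$. Then $J(\chi')\ge1$ and
$\mu(\chi')\le1/m$, which proves the claim.

\medskip\noindent
{\em Step $2$}. We show that
\begin{equation}
|A+\mathcal SA-2\mathcal TA|_1\le Cm^{-1/2}.\tag{5.2}
\end{equation}
By (4.8) and the bound on $s_u$, we have $D_u\le CN^r/m$. Let $B$ be a Hermitian
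operator on $V$ with $\|B\|\le1$, and put $Z:=P(B_0+B_1)(1-P)$. Since
$$
ZZ^*\le4P,\qquad Z^*Z\le4B_0PB_0+4B_1PB_1+8P,
$$
the marginals of $ZZ^*$ and $Z^*Z$, as operators on $V\otimes V$, are bounded. Now let
$Z$ act on the factors $0,1$ of $V^{\otimes(r+1)}$. Then $\Pi Z=Z$, and Lemma 2.1 applies
to $X:=\Alt Z(1-\Pi)\Alt$. We have $X^*X\le\Alt(2Z^*Z+8\Pi)\Alt$. The marginals of
$Z^*Z$, and by Lemma 4.2 those of $\Pi$, are $O(N^{r-1})$. As $\tr|A|=N$, we get
$\tr(|\bA|X^*X)\le CN^r$, and so
\begin{equation}
|\tr(\Alt\bA Z^*)-\tr(\Alt\bA\Pi Z^*)|\le CN^rm^{-1/2}.\tag{5.3}
\end{equation}

To bound the second trace, note that $ZP_1=0$. Hence
$Z\Pi Z^*\le C\sum_{\beta\ge2}ZP_\beta Z^*$ by Lemma 4.2. On the three factors
$0,1,\beta$, the operator $ZP_\beta Z^*$ has bounded marginals. For the marginals on $0$
and $1$, first take the trace over $\beta$, which gives at most $CZZ^*$. For the marginal
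on $\beta$, take $Y\ge0$ and use the bound on $\tr_1(Z^*Z)$ to get
$$
\tr(Y_\beta ZP_\beta Z^*)=\tr(Z^*Z\,Y_\beta^{1/2}P_\beta Y_\beta^{1/2})\le C\tr Y.
$$
Thus the marginals of $Z\Pi Z^*$ on $V^{\otimes(r+1)}$ are $O(N^{r-2})$. By the
Cauchy-Schwarz inequality,
$$
|\tr(\Alt\bA\Pi Z^*)|^2\le\tr(|\bA|\Pi)\,\tr(|\bA|Z\Pi Z^*)\le CN^{2r-1}.
$$
On $V\otimes V$ we have $\tr Z=0$, and $|\tr(A_1Z^*)|\le CN$ by the same inequality,
since $Z^*=Z^*P$. As $N\ge cm$, we conclude from (5.3) and (4.1) that
$$
\bigl|\tr\bigl((A_0+A_1)(1-P)(B_0+B_1)P\bigr)\bigr|\le CNm^{-1/2}.
$$
The image of $P$ consists of symmetric tensors. So this trace equals
$$
2\tr(A_0B_0P)+2\tr(A_1B_0P)-4\tr(A_0PB_0P).
$$
Replacing $P$ by $\hat P=P(1+O(1/m))P$ changes it by $O(N/m)$, once more by the
Cauchy-Schwarz inequality and the bounds on the marginals. The marginals of $\hat P$ are
$2^n+O(1/m)$. The trace is therefore
$2^{n+1}\tr(B(A+\mathcal SA-2\mathcal TA))+O(N/m)$. Since $B$ is arbitrary, (5.2) follows.

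\medskip\noindent
{\em Step $3$}. Put $Y:=(1-\mathcal T)A$. By (5.2) and Lemma 3.8, we have
$|(1-\mathcal T)Y|_1\le Cm^{-1/2}$. Hence $|Y-\mathcal T^iY|_1\le Cim^{-1/2}$ for $i\le m$.
Sum this over $0\le i<l:=\lceil m^{1/4}\rceil$, and use
$\sum_{i<l}\mathcal T^iY=A-\mathcal T^lA$. We get $l|Y|_1\le C+Cl^2m^{-1/2}$, that is,
$|Y|_1\le Cm^{-1/4}$. Since $A-\mathcal SA=(1+\mathcal T)Y+(\mathcal T^2-\mathcal S)A$, the
function $g:=\sigma(A)$ satisfies
\begin{equation}
|A-\Op(g)|_1\le Cm^{-1/4}.\tag{5.4}
\end{equation}

Put $b(x,y):=m^{-n}|K_m(x,y)|^2$ and $\gamma:=1-g$. Then $1\le\gamma\le CN$ and
$\|\gamma\|_{L^1}\le C$. We have $\sigma(\Op(g))=\int b(\cdot,y)g(y)\,dv_u(y)$ and
$\int b(x,y)\,dv_u(y)=1+O(1/m)$. So applying $\sigma$ to (5.4) shows that
$\int b(x,y)(\gamma(x)-\gamma(y))\,dv_u(y)$ has $L^1$ norm $O(m^{-1/4})$. Multiply by
$\log\gamma(x)$, integrate and symmetrize. Since
$(t-t')(\log t-\log t')\ge(t-t')^2/(t+t')$, we obtain
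$$
\iint b(x,y)\,\frac{(g(x)-g(y))^2}{\gamma(x)+\gamma(y)}=\tO(m^{-1/4}).
$$
By the Cauchy-Schwarz inequality, $\iint b(x,y)|g(x)-g(y)|=\tO(m^{-1/8})$. Define
$$
\Theta(\varrho):=\varrho^{-2n}\iint_{d(x,y)\le\varrho}|g(x)-g(y)|\,dv_0\,dv_0.
$$
By Lemma 3.3(iii), $b\ge cm^n$ where $d(x,y)\le m^{-1/2}$. Hence
$\Theta(m^{-1/2})=\tO(m^{-1/8})$.

Let $I(t)$ be the integral of $|g(\exp_xtw)-g(x)|$ over all unit tangent vectors $(x,w)$
of $\omega_0$. The geodesic flow preserves the Liouville measure, so $I(it)\le iI(t)$ for
positive integers $i$. For small $\varrho$, polar coordinates show that $\Theta(\varrho)$ is
comparable to $\int_0^1I(t\varrho)t^{2n-1}dt$. Therefore
\begin{equation}
\Theta(\varrho)=\tO(m^{1/10-1/8})=o(1)\qquad
\text{for }\varrho:=\lceil m^{1/10}\rceil m^{-1/2}.\tag{5.5}
\end{equation}

\medskip\noindent
{\em Step $4$}. Write $\pr_ug=\theta_{\xi,u}$ and $g^\perp:=g-\theta_{\xi,u}$. Here
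$|\xi|\le C\|g\|_{L^1}\le C$. By (5.4) and (3.2), $|A-\xi_m-\Op(g^\perp)|_1=o(1)$. Since
$|A-\xi_m|_1\ge\|\chi\|_T$, Step 1 gives $\|g^\perp\|_{L^1}\ge c$.

Let $f_0(x)$ be the average of $\operatorname{sgn}g^\perp(y)$ for the measure
$(1-d(x,y)/\varrho)_+\,dv_0(y)$. Then $f_0$ is $T_c$-invariant, $|f_0|\le1$, and $f_0$ has
Lipschitz constant at most $Cm^{2/5}$. We have
$$
g^\perp(x)\operatorname{sgn}g^\perp(y)\ge|g^\perp(x)|-2|g^\perp(x)-g^\perp(y)|,
$$
and $\theta_{\xi,u}$ is uniformly Lipschitz. So (5.5) yields
\begin{equation}
\int_Mf_0\,g^\perp dv_u\ge\|g^\perp\|_{L^1}-C\Theta(\varrho)-C\varrho\ge c.\tag{5.6}
\end{equation}

\medskip\noindent
{\em Step $5$}. We now construct admissible functions, following the deformation argument
of \cite{LS}. All functions in this step are $T_c$-invariant. Consider the equation
$$
(1-\pr_0)(1-\pr_u)(s_u-f)=0
$$
for $u\in W^{4,4n}\cap\Ker\pr_0$ near $0$ and $f\in L^{4n}$. Since $\omega_0$ is extremal,
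$(u,f)=(0,0)$ is a solution. The derivative in $u$ there is a nonzero multiple of the
Lichnerowicz operator. As $T$ is maximal, the kernel of this operator on invariant
functions is $\operatorname{Im}\pr_0$. By the implicit function theorem, there is
$\varepsilon>0$, independent of $m$, such that each $f$ with $|f|\le\varepsilon$ gives a
solution $u=u(f)$. It depends continuously on $f$, and it is small in
$W^{4,4n}\subset C^{3,1/2}$. For small $u$ we have
$\operatorname{Im}\pr_0\cap\Ker\pr_u=0$. Hence
\begin{equation}
s_u-\pr_us_u=f-\pr_uf.\tag{5.7}
\end{equation}

Let $\mathcal K$ be the set of invariant $f$ with $|f|\le\varepsilon$ and Lipschitz constant
at most $m^{2/5}$. For $f\in\mathcal K$ we have $\|f\|_{C^{1/2}}\le Cm^{1/5}$. Equation (5.7)
is elliptic and linear in the fourth derivatives of $u$. Its coefficients and its other
terms involve at most three derivatives of $u$, so they are bounded in $C^{1/2}$, apart from
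$f$ itself. Schauder's estimate gives $\|u\|_{C^{4,1/2}}\le Cm^{1/5}$, and (5.7) bounds
$s_u$. So $u(f)$ is admissible, with a constant $C_0$ depending only on $(M,L,h_0)$. We use
this $C_0$ throughout.

\medskip\noindent
{\em Step $6$}. The set $\mathcal K$ is convex, symmetric and compact in $L^2(dv_0)$, and on
it the $L^2$ and uniform topologies agree. For $f\in\mathcal K$, form $g^\perp$ from
$u=u(f)$, and put $\Gamma(f):=g^\perp dv_u/dv_0$. This is continuous in $f$. Send $f$ to the
point of $\mathcal K$ nearest to $f-\Gamma(f)$. By Schauder's theorem this map has a fixed
point $f$, and the fixed point satisfies
$$
\int_M(f'-f)\,g^\perp dv_u\ge0\qquad\text{for all }f'\in\mathcal K.
$$
Take $f'=-c'f_0$, where $f_0$ is the function of Step 4 for this $u$, and $c'>0$ is a
constant so small that $f'\in\mathcal K$. By (5.7) and (5.6),
$$
-\int_M(s_u-\pr_us_u)\,g\,dv_u=-\int_Mf\,g^\perp dv_u\ge c'\int_Mf_0\,g^\perp dv_u\ge c.
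$$
Since $D_u\ge0$, (4.8) gives $\mu(\chi)\ge c/m$ for $m\gg1$. This proves Theorem I.\qed

\section{Proofs of Theorem II and Main Theorem}

\noindent
{\em Proof of Theorem II}: We use only the extremal metric, that is, $u=0$. Fix a finite
$k\ge2$, and normalize $\chi$ by (5.1). For $1\le i\le k$, let $\chi^i$ be the quotient
filtration of $V_{im}$ induced from $S^iV_m$, with its weights divided by $i$. All its
weights are at most $0$. Write $\zeta^i:=\zeta_{im,km}$, and put
$$
y_i:=\langle\zeta^i,\chi^i\rangle_{im}-\langle\zeta^1,\chi\rangle_m.
$$
Then $y_1=0$, and $y_k$ is the weight $\mu(\chi)$ of $(H_k)$. By (2.3), the eigenvalues of
$\zeta^i$ on $V_{im}$ lie in $[1/2,2]$. Hence $\|\chi^i\|\le4$ whenever $y_i\ge0$.

For $i\ge2$, put $i':=\lfloor i/2\rfloor$ and $i'':=i-i'\le2i'$. The filtration $\chi^i$ is
induced from $\chi^{i'}$ and $\chi^{i''}$ by the multiplication map
$V_{i'm}\otimes V_{i''m}\to V_{im}$. Apply Lemma 2.1 to each $T$-weight space of this map,
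and add the resulting numbers $D$, multiplied by the eigenvalues of $\zeta^i$. Call the sum
$N_{im}D^i$. Now use (3.6) at level $i'm$ with $\eta=\zeta^i$. Since
$s_0-\bar s=\theta_{\ex,0}$, it follows from (2.3) and (3.2) that the two marginals of
$P^\eta$ are
$$
\frac{N_{im}}{N_{i'm}}\Bigl\{(\zeta^{i'})_{i'm}+o\Bigl(\frac1{im}\Bigr)\Bigr\},\qquad
\frac{N_{im}}{N_{i''m}}\Bigl\{(\zeta^{i''})_{i''m}+o\Bigl(\frac1{im}\Bigr)\Bigr\}.
$$
Therefore, uniformly in $i$ and $k$,
\begin{equation}
iy_i=i'y_{i'}+i''y_{i''}+D^i+o(1/m)\bigl(\|\chi^{i'}\|+\|\chi^{i''}\|\bigr),
\qquad D^i\ge0.\tag{6.1}
\end{equation}

The number $D^2$ is at least half of its value for $k=2$, where $\zeta^2=1$. For $k=2$,
Theorem I with $p=0$ and (6.1) give $D^2\ge c/m$. So there is $\delta>0$, independent of $k$,
such that $z_i:=miy_i$ satisfies $z_2\ge4\delta$ for $m\gg1$. By (6.1) we also have
$z_i\ge z_{i'}+z_{i''}-\delta/2$ for $m\gg1$, provided $z_{i'}$ and $z_{i''}$ are
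nonnegative. Thus $z_3\ge7\delta/2$, and by induction $z_i\ge\delta i+\delta/2$ for all
$2\le i\le k$. Hence $y_k\ge\delta/m$, with a threshold for $m$ independent of $k$. The case
$k=\infty$ follows by passing to the limit.\qed

\medskip\noindent
{\em Proof of Main Theorem}: Each of (b) and (c) implies (d). So it remains to deduce (a)
from (d). Every curve has a metric of constant curvature, and we assume $n\ge2$.

A normal ample $T$-equivariant test configuration $(\mathcal X,\mathcal L)$ defines
filtrations $\chi_j$ of $V_j$ for divisible $j$. We divide their weights by $j$, so that they
are uniformly bounded. For $m$ sufficiently divisible, $\chi_{km}=(\chi_m)^k$, and (cf.\
\cite{BHJ})
$$
\bar\chi_j=F_0-\frac{\operatorname{DF}(\mathcal X,\mathcal L)}{2j}+O(j^{-2})
$$
with $F_0$ constant. The relative Donaldson-Futaki invariant of \cite{Sz} is
$\operatorname{DF}_T=\operatorname{DF}+2\lim_j\langle\ex,\chi_j\rangle_j$. The functions
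$\xi\mapsto J(\chi_j+\xi)$ are convex, and they converge to the non-Archimedean
$J$-functional of the twist by $\xi$, which is proper modulo scalars. Hence $J_T(\chi_j)$
converges to the reduced functional $J_T^{\mathrm{NA}}(\mathcal X,\mathcal L)$.

For $(H_k)$, formula (2.3) gives
\begin{equation}
m\,\mu(\chi_m)\longrightarrow\tfrac12(1-1/k)\operatorname{DF}_T.\tag{6.2}
\end{equation}
For $(S_p)$, the weights of $Q$ as a quotient of $E$ are at most its weights as a subspace of
$V_{2m}\otimes\Lambda^pV_m$. By Proposition 4.5, this subspace misses only a fraction $O(1/N)$
of the dimension. So $(p+2)w(\chi_m)\le2\bar\chi_{2m}+p\bar\chi_m+O(m^{-n})$, and (4.7) gives
\begin{equation}
m\,\mu(\chi_m)\le\frac{\operatorname{DF}_T}{2(p+2)}+O(m^{1-n})+o(1).\tag{6.3}
\end{equation}
In either case, (d) implies $\operatorname{DF}_T\ge2\delta J_T^{\mathrm{NA}}$ for all such test
configurations. Moreover, $T$ is the identity component of its centralizer in $\Aut(M,L)$.
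Indeed, the unipotent part of this component lies in $G(T)$ and fixes $\hat M$, whereas (1.1)
makes the stabilizer finite. Thus $(M,L)$ is uniformly K-stable relative to the maximal torus
$T$. By \cite{Tr}, Theorem C, with both weights equal to $1$, this condition is equivalent to
the existence of an extremal metric in $c_1(L)$.\qed

\medskip\noindent
{\em Remark $6.4$}. Formulas (6.2) and (6.3) hold for all $n\ge1$. Apply them to a test
configuration with $J_T^{\mathrm{NA}}>0$, such as a deformation to the normal cone of a
$T$-fixed point with small parameter. They show that the factor $1/m$ in (1.1) cannot be
replaced by one of larger order, on any polarized manifold and for any of the points $(S_p)$
and $(H_k)$.

\end{document}
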